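\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\En}{\mathcal E}
\newcommand{\Ent}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\e}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\Dd}{\Delta_\delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\title{Hydrodynamic limit and large deviations\\ for the dynamic Heisenberg model}
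\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the classical Heisenberg ferromagnet on a periodic lattice of mesh
$\delta$, evolving by precession, damping and thermal noise of intensity $\e$.
We show that spins in local equilibrium around a topologically trivial profile
follow the Landau--Lifshitz--Gilbert equation as soon as
$\e\log\delta^{-1}\to0$ for $d=2$, or $\e\,\delta^{2-d}\to0$ for $d\geq3$. This
condition cannot be weakened. For $d\geq3$ it allows the temperature to vanish
arbitrarily slowly. The damping may be zero, in which case the microscopic
dynamics is Hamiltonian, and no ergodicity is assumed. In the same regime we
prove a large deviation upper bound. For positive damping we prove the matching
lower bound at all smooth trajectories and, when $d=2$, at all trajectories
whose cost lies below the bubbling threshold.
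\end{abstract}

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{eq}
d\si=\big[\gamma\,\si\times\Dd\si+\alpha\,(\si\times\Dd\si)\times\si\big]\,dt
+\sqrt{2\alpha\e}\;\si\times\circ\,dW,
\end{equation}
posed on the lattice of mesh $\delta=1/N$ in the unit torus $\T^d$, with
$d\geq2$. Each spin $\si_x$ is a unit vector of $\R^3$, $\Dd$ is the lattice
Laplacian, and $\dot W$ is space-time white noise on the lattice. The constants
$\gamma\in\R$ and $\alpha\geq0$ measure precession and damping. This is the
classical Heisenberg ferromagnet with Brown's thermal forcing \cite{Br},
observed on microscopic times of order $N^2$. It preserves the nearest-neighbour
Gibbs measure at inverse temperature
\[\beta=\delta^{d-2}/\e.\]
For $\gamma=0$ it is the Langevin dynamics of that measure, and for $\alpha=0$
it is a Hamiltonian system.

When $\e$ and $\delta$ are small, the spins are expected to follow the
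Landau--Lifshitz--Gilbert equation
\begin{equation}\label{llg}
\partial_tu=\gamma\,u\times\Delta u+\alpha\,(u\times\Delta u)\times u,
\qquad |u|=1.
\end{equation}
For $\alpha>0$, another trajectory $u$ should be observed with probability about
$\exp(-I_T(u)/\e)$, where
\begin{equation}\label{action}
I_T(u)=\frac1{4\alpha}\int_0^T\big|\partial_tu-\gamma\,u\times\Delta u
-\alpha\,(u\times\Delta u)\times u\big|^2_{L^2}\,dt.
\end{equation}
The problem is to decide at which temperatures these predictions are correct.

At zero temperature and without damping, the continuum limit goes back to Sulem,
Sulem and Bardos \cite{SSB}. At positive temperature, Gao, Kirkpatrick,
Marzuola, Mattingly and Newhall \cite{GKMMN} derived \eqref{llg} for
$\gamma=0$, with $\beta$ growing like a power of $N$. Kohn, Reznikoff and
Vanden-Eijnden \cite{KRV} proposed to study thermal effects in magnets through
actions of the form \eqref{action}. Brze\'zniak, Goldys and Jegaraj \cite{BGJ}
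proved a large deviation principle for the continuum equation on an interval. We
know of no derivation of \eqref{llg} or of \eqref{action} from \eqref{eq} in
which $\beta$ may grow more slowly than every power of $N$. The obstacle is that
thermal fluctuations carry an exchange energy of order $N^2/\beta$, whereas the
macroscopic profile has energy of order one. Estimates based on the energy
therefore lose sight of the profile once $\beta\ll N^2$.

A similar obstacle appears for reaction-diffusion equations driven by a noise of
intensity $\e$ and correlation length $\delta$. Hairer and Weber \cite{HW}
treated the joint limit for the cubic equation in dimensions two and three, by
means of regularity structures. Cerrai and Debussche \cite{CD} then showed that
no solution theory for the white noise equation is needed. They use the weak
convergence approach \cite{DE,BDM} to reduce the problem to a comparison between
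the controlled equation and its skeleton, and they carry out the comparison
after subtracting the Gaussian fluctuation. In this way only the
\emph{amplitude} of the fluctuation has to vanish, while its energy may diverge.
On the torus, the resulting condition is
\begin{equation}\label{scaling}
\e\,\Lambda(\delta)\to0,\qquad
\Lambda(\delta):=\begin{cases}\log\delta^{-1},&d=2,\\
\delta^{2-d},&d\geq3.\end{cases}
\end{equation}

Here we carry this idea over to \eqref{eq}, for which \eqref{scaling} means
\[\beta/\log N\to\infty\quad(d=2),\qquad\qquad\beta\to\infty\quad(d\geq3).\]
Let $u$ be a smooth solution of \eqref{llg} on $[0,T]$, with $u(0)$ homotopic to
a constant, and start \eqref{eq} from the local Gibbs state around $u(0)$.
Theorem \ref{hydro} states that, for all $\alpha\geq0$,
\begin{equation}\label{rate}
\sup_{t\leq T}\,\E\,\frac1{N^d}\sum_x|\si_x(t)-u(t,x)|^2
\leq c\,\big(\e\Lambda(\delta)+\delta^4\big).
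\end{equation}
The term $\e\Lambda(\delta)$ is optimal and \eqref{scaling} cannot be weakened
(Lemma \ref{mermin}). For $d\geq3$ the bound is $c\,(\beta^{-1}+N^{-4})$, so it
is also informative at fixed temperature. For $\alpha=0$ it is a hydrodynamic
limit for a deterministic system, obtained without the ergodicity that is
usually assumed or enforced by added noise \cite{OVY}. Under \eqref{scaling},
Theorem \ref{ldp} gives a large deviation upper bound on all closed sets, and
identifies \eqref{action} as the exact cost of every smooth trajectory. For
$d=2$, the two bounds match on all events of cost smaller than
$4\pi-\frac12\int|\nabla u(0)|^2$.

The subtraction used in \cite{CD} is not available on the sphere, and our drift
is not dissipative. We subtract the thermal energy by means of the entropy
instead, using a modulated free energy. The new step is Lemma \ref{current}.
Gaussian domination \cite{FSS} makes the modulated free energy non-negative, and
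applying this fact to a \emph{rotated} state bounds the non-linear part of the
spin current. This single inequality replaces the local ergodic theorems of the
theory of hydrodynamic limits. Slowly varying rotations are the classical tool
of \cite{Me,Pf}. The Gronwall argument is modelled on the relative entropy
method \cite{Y}, on its modulated form \cite{BJW}, and on weak-strong uniqueness
for \eqref{llg} \cite{DS,DIP}. The exponential estimates of Section
\ref{sec-ldp} follow \cite{KOV}.

Our results have the following limitations. We do not prove the lower bound at
singular trajectories. This is the same kind of restriction as in the work of
Gess, Heydecker and Wu \cite{GHW} on the three-dimensional Navier--Stokes
equations. The initial data are thermal, and not deterministic. If $u(0)$ is not
homotopic to a constant, we lose a factor $\log\delta^{-1}$ in the first term of
\eqref{rate}. Finally, at fixed $\beta$ one expects an equation with modified
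coefficients \cite{HH}, and we only bound the deviation from \eqref{llg}.

\section{Notations}

Throughout, $N\geq4$ is even, $\delta=1/N$, $\e\in(0,1/2]$ and
$\T_\delta=(\delta\mathbb Z/\mathbb Z)^d$. Constants $c$ never depend on $\e$ or
$\delta$. We write $H=L^2(\T^d;\R^3)$, with scalar product $\la\cdot,\cdot\ra$
and norm $|\cdot|_H$. A function on $\T_\delta$ is identified with the step
function that is constant on the cells $x+[0,\delta)^d$. In a lattice
expression, a smooth function $v$ stands for its restriction to $\T_\delta$,
also denoted by $v^\delta$.

Sums over $\{x,y\}$ run over unordered pairs of neighbours. We set
\[(\Dd v)_x=\delta^{-2}\sum_{y\sim x}(v_y-v_x),\qquad
\Lip(v)=\delta^{-1}\max_{\{x,y\}}|v_x-v_y|,\]
\[\En_\delta(v)=-\frac12\la v,\Dd v\ra
=\frac{\delta^{d-2}}2\sum_{\{x,y\}}|v_x-v_y|^2,\qquad
\En(v)=\frac12\int_{\T^d}|\nabla v|^2.\]
The eigenvalues $a_p$ of $-\Dd$ are indexed by
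$p\in\mathbb Z^d\cap(-N/2,N/2]^d$, and satisfy
$16|p|^2\leq a_p\leq4\pi^2|p|^2$. Hence
\begin{equation}\label{green}
\sum_{p\neq0}\frac1{a_p}\leq c\,\Lambda(\delta),\qquad
\sum_p\frac1{a_p+\lambda}\geq c^{-1}\Lambda(\delta).
\end{equation}
The second bound holds for $\lambda=1$ and all $\delta$. With a constant
independent of $\lambda$, it also holds for each $\lambda\geq1$ once $\delta$ is
small enough.

The configuration space $\Sigma=(S^2)^{\T_\delta}$ carries the Riemannian metric
induced by $H$. We denote its normalized volume by $d\si$, and its gradient and
divergence by $\grad$ and $\dv$. The projection on the tangent space at $\si$ is
$P_\si v=(\si\times v)\times\si$. For $\phi:\T_\delta\to\R^3$ we have
$\grad\la\phi,\si\ra=P_\si\phi$ and $\dv(\phi\times\si)=0$.

The relative entropy of two probability measures is denoted by
$\Ent(\rho|\mu)$. We recall that
\begin{equation}\label{ent1}
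\E_\rho G\leq\Ent(\rho|\mu)+\log\E_\mu e^G,
\end{equation}
with equality when $\rho$ is proportional to $e^G\mu$. In particular, for every
event $A$,
\begin{equation}\label{ent2}
\rho(A)\,\log\frac1{\mu(A)}\leq\Ent(\rho|\mu)+\log2.
\end{equation}

Finally, we use the Gaussian domination inequality of Fr\"ohlich, Simon and
Spencer \cite{FSS}. Since $N$ is even, every $b:\T_\delta\to\R^3$ satisfies
\begin{equation}\label{GD}
\int_\Sigma e^{-\En_\delta(\si-b)/\e}\,d\si
\leq\int_\Sigma e^{-\En_\delta(\si)/\e}\,d\si=:\mathcal Z.
\end{equation}

\section{The model}

In \eqref{eq}, $W_x=\delta^{-d/2}B_x$, where the $B_x$ are independent standard
Brownian motions in $\R^3$. The equation has smooth coefficients on the compact
manifold $\Sigma$, so it is globally well posed. Let
$\mu=\mathcal Z^{-1}e^{-\En_\delta/\e}d\si$ be the Gibbs measure. For a vector
field $Y$ on $\Sigma$ we put $\dv_\mu Y=\e\dv Y+\la\Dd\si,Y\ra$. Then
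\begin{equation}\label{ibp}
\E_\mu[g\dv_\mu Y]=-\e\,\E_\mu\la Y,\grad g\ra,\qquad
\dv_\mu(\phi\times\si)=\la\phi,\si\times\Dd\si\ra.
\end{equation}
The generator of \eqref{eq} is
\[LF=\gamma\,\la\si\times\Dd\si,\grad F\ra+\alpha\dv_\mu\grad F.\]
The field $\si\times\Dd\si$ is divergence free and preserves $\En_\delta$. Thus
$\mu$ is invariant and $\E_\mu[gLg]=-\alpha\e\,\E_\mu|\grad g|_H^2$.

For a law $\rho$ on $\Sigma$ and a profile $b:\T_\delta\to\R^3$, the
\emph{modulated free energy} is
\begin{equation}\label{M}
\begin{aligned}
\M(\rho,b)&=\e\,\Ent(\rho|\mu)+\E_\rho\la\Dd b,\si\ra+\En_\delta(b)\\
&=\e\,\Ent(\rho|d\si)+\E_\rho\,\En_\delta(\si-b)+\e\log\mathcal Z.
\end{aligned}
\end{equation}
By \eqref{ent1} and \eqref{GD},
\begin{equation}\label{pos}
\M(\rho,b)\geq0\qquad\text{for all $\rho$ and $b$.}
\end{equation}
Given $U:\T_\delta\to SO(3)$, let $U\rho$ be the image of $\rho$ under
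$\si\mapsto(U_x\si_x)_x$. This map preserves $d\si$. Hence, with $w=\si-b$, the
second line of \eqref{M} gives
\begin{equation}\label{rot}
\M(U\rho,Ub)=\M(\rho,b)
+\delta^{d-2}\sum_{\{x,y\}}\E_\rho\big[w_x\cdot(1-U_x^TU_y)w_y\big].
\end{equation}

We measure the distance between $\rho$ and $b$ by
\[\G(\rho,b)=\M(\rho,b)+\frac12\,\E_\rho|\si-b|_H^2.\]
By \eqref{ent1}, the minimizer of $\G(\cdot,b)$ is the \emph{local Gibbs state}
\[\nu_b(d\si)\propto\exp\big(\e^{-1}\la b-\Dd b,\si\ra\big)\,\mu(d\si).\]
From now on $u_0\in C^\infty(\T^d;S^2)$ is fixed. We put $\kappa=1$ if $u_0$ is
homotopic to a constant, and $\kappa=\log\delta^{-1}$ otherwise. Lemma
\ref{gibbs} shows that
\begin{equation}\label{init}
\G(\nu_{u_0},u_0)\leq c\,\big(\kappa\,\e\Lambda(\delta)+\delta^4\big).
\end{equation}

The next two assumptions are needed only for the large deviation result.

\begin{Hypothesis}\label{H1}
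As $\e\to0$, we have $\delta=\delta(\e)\to0$ and $\e\Lambda(\delta)\to0$.
\end{Hypothesis}

\begin{Hypothesis}\label{H2}
The initial law $\pi_\e$ is supported in
$A_\e=\{|\si-u_0^\delta|_H\leq r_\e\}$ for some $r_\e\to0$, and
$\pi_\e\leq\exp\big((\En(u_0)+o(1))/\e\big)\,\mu$.
\end{Hypothesis}

Hypothesis \ref{H2} holds for $\pi_\e=\mu(\cdot\,|A_\e)$, provided that
$r_\e\to0$ and that the right-hand side of \eqref{init} is $o(r_\e^2)$. Indeed,
in that case $\nu_{u_0}(A_\e)\to1$ by Chebyshev's inequality, and
$\e\Ent(\nu_{u_0}|\mu)\to\En(u_0)$ by \eqref{M}. Then \eqref{ent2} gives the
required lower bound on $\mu(A_\e)$. Conversely, \eqref{M} shows that the two
hypotheses imply
\begin{equation}\label{prepared}
\G(\pi_\e,u_0)\to0.
\end{equation}

\section{The skeleton equation}

The controlled version of \eqref{llg} is
\begin{equation}\label{skel}
\partial_tu=\gamma\,u\times\Delta u+\alpha\,(u\times\Delta u)\times u
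+\varphi\times u,\qquad u(0)=u_0.
\end{equation}
Let $\W$ be the set of $u\in C([0,T];H)$ such that $u(0)=u_0$, $|u|=1$ and
$\sup_t\En(u(t))<\infty$. For $u\in\W$ we interpret $u\times\Delta u$ as the
distribution
\[m(u)=\sum_i\partial_i(u\times\partial_iu).\]
If $m(u)\in L^2(0,T;H)$, then testing it against $u\times\phi$ shows that
\[\tau(u):=m(u)\times u=\Delta u+|\nabla u|^2u.\]

When $\alpha>0$, we define $I_T(u)$ by \eqref{action} if $u\in\W$ and both
$\partial_tu$ and $m(u)$ belong to $L^2(0,T;H)$. When $\alpha=0$, we set
$I_T(u)=0$ if $u\in\W$ and $\partial_tu=\gamma\,m(u)$. In all other cases
$I_T(u)=+\infty$. Since weak solutions need not obey an energy balance, we also
introduce
\[\hat I_T(u)=\max\Big\{I_T(u),\ \sup_{t\leq T}\En(u(t))-\En(u_0)\Big\}.\]
Let $\alpha>0$, and let $u$ belong to the class of strong trajectories
\[\V=\W\cap H^1(0,T;H)\cap L^2(0,T;H^2).\]
If $g$ denotes the expression inside the norm in \eqref{action}, then
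\[\frac d{dt}\En(u)=-\alpha|\tau(u)|_H^2-\la\tau(u),g\ra
\leq\frac1{4\alpha}|g|_H^2.\]
Thus $\hat I_T=I_T$ on $\V$.

\begin{Theorem}\label{two}
Let $d=2$ and $\alpha>0$.
\begin{enumerate}
\item If $\hat I_T(u)<4\pi-\En(u_0)$, then $u\in\V$.
\item Every $u\in\V$ is the limit in $C([0,T];H)$ of smooth $u_k\in\W$ such that
$I_T(u_k)\to I_T(u)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
1. We follow the method of Struwe \cite{St}. There is $E_*<4\pi$ such that, for
almost every $t$, the map $v=u(t)$ satisfies $\En(v)\leq E_*$ and
\[-\Delta v^i=\sum_j(v^i\nabla v^j-v^j\nabla v^i)\cdot\nabla v^j-\tau^i,
\qquad\tau=\tau(v)\in H.\]
By a theorem of Sharp and Topping \cite{ST}, an $H^1$ solution of
$-\Delta v=\Omega\cdot\nabla v+f$ in a planar domain, with $\Omega\in L^2$
antisymmetric and $f\in L^p$, $1<p<2$, belongs to $W^{2,p}_{\rm loc}$. Taking
$p=4/3$ we get $\nabla v\in L^4$, and hence $v\in H^2$.

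Now $\int|D^2v|^2=\int|\Delta v|^2=|\tau|_H^2+\int|\nabla v|^4$. Moreover, for
$r\leq1/4$, the local Ladyzhenskaya inequality \cite{St} reads
\[\int|\nabla v|^4\leq c_0\Big(\sup_x\int_{B_r(x)}|\nabla v|^2\Big)
\Big(\int|D^2v|^2+r^{-2}\int|\nabla v|^2\Big).\]
Let $r$ be the largest radius in $(0,1/4]$ for which the supremum is at most
$1/(2c_0)$. Then
\begin{equation}\label{h2}
\int|D^2v|^2\leq2|\tau|_H^2+c\,r^{-2}.
\end{equation}
We claim that $r^{-1}\leq c\,(1+|\tau|_H)$, with $c$ depending only on $E_*$. If
not, there are maps $v_k$ with $r_k\to0$ and $r_k|\tau(v_k)|_H\to0$. Choose
$x_k$ attaining the supremum. By \eqref{h2}, the maps $v_k(x_k+r_k\,\cdot)$ are
bounded in $H^2_{\rm loc}(\R^2)$. A subsequence converges in $H^1_{\rm loc}$ to
a non-constant harmonic map from $\R^2$ to $S^2$ of energy at most $E_*$. This
is impossible, because the energy of such a map is a positive multiple of $4\pi$
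\cite{SU,EW}. The claim and \eqref{h2} give $u\in L^2(0,T;H^2)$.

2. Set $u(t)=u_0$ for $t<0$. Note that $\nabla u\in L^4((-1,T)\times\T^2)$, by
Ladyzhenskaya's inequality. Let $j_k$ be a parabolically rescaled mollifier
supported in $(0,k^{-2})\times B_{1/k}$, and put
\[v_k=j_k*u+u_0-j_k*u_0.\]
Then $v_k$ is smooth and $v_k(0)=u_0$. By Poincar\'e's inequality, the mean
square oscillation of $u$ on a cylinder $C=(t-k^{-2},t)\times B_{1/k}(x)$ is at
most
\[c\Big(\int_C|\nabla u|^4\Big)^{1/2}+c\int_C|\partial_tu|^2.\]
This tends to zero uniformly in $(t,x)$, so $|v_k|\to1$ uniformly. We also have
$v_k\to u$ in $H^1(0,T;H)\cap L^2(0,T;H^2)$ and $\nabla v_k\to\nabla u$ in
$L^4$. By the chain rule and dominated convergence, $u_k=v_k/|v_k|$ converges to
$u$ in the same norms. Therefore $I_T(u_k)\to I_T(u)$.
\end{proof}

\section{The hydrodynamic limit}

We compare \eqref{skel} with the controlled system
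\begin{equation}\label{controlled}
d\si=\big[\gamma\,\si\times\Dd\si+\alpha P_\si\Dd\si+\varphi\times\si\big]\,dt
+\sqrt{2\alpha\e}\;\si\times\circ\,dW.
\end{equation}
The choice $\varphi=0$ gives back \eqref{eq} and \eqref{llg}.

\begin{Theorem}\label{hydro}
Let $\alpha\geq0$ and $\gamma\in\R$. Let $u:[0,T]\times\T^d\to S^2$ and
$\varphi:[0,T]\times\T^d\to\R^3$ be smooth and satisfy \eqref{skel}. There is a
constant $c$ such that, for all $\e$, $\delta$ and all initial laws $\rho_0$,
the law $\rho_t$ at time $t$ of the solution of \eqref{controlled} satisfies
\begin{equation}\label{main}
\sup_{t\leq T}\G(\rho_t,u(t))\leq c\,\big(\G(\rho_0,u_0)+\delta^4\big).
\end{equation}
In particular, if $\rho_0=\nu_{u_0}$, then
\begin{equation}\label{main2}
\sup_{t\leq T}\E\,|\si(t)-u^\delta(t)|_H^2
\leq c\,\big(\kappa\,\e\Lambda(\delta)+\delta^4\big).
\end{equation}
\end{Theorem}

The proof rests on the following bound for the spin current. For a smooth map
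$w$, the Cauchy--Schwarz inequality bounds $\la\phi,w\times\Delta w\ra$ in terms
of $\En(w)^{1/2}|w|_H$. The lemma says that the energy, which here is
dominated by thermal fluctuations, can be replaced by the modulated free energy.

\begin{Lemma}\label{current}
Let $\rho$ have finite entropy, let $b,\phi:\T_\delta\to\R^3$, and put
$w=\si-b$. Then
\[\big|\E_\rho\la\phi,w\times\Dd w\ra\big|
\leq3\sqrt{2d}\,\Lip(\phi)\,\M(\rho,b)^{1/2}\,
\big(\E_\rho|w|_H^2\big)^{1/2}.\]
\end{Lemma}

\begin{proof}
It is enough to treat $\phi=\psi e$, with $\psi$ scalar and $e$ a coordinate
vector, and to obtain the constant $\sqrt{2d}$. We have
\[\la\psi e,w\times\Dd w\ra
=\delta^{d-2}\sum_{\{x,y\}}(\psi_x-\psi_y)\,e\cdot(w_x\times w_y).\]
For $s\in\R$, let $U_x$ be the rotation of angle $s\psi_x$ around $e$. Then
$U_x^TU_y$ is the rotation of angle $\theta=s(\psi_y-\psi_x)$, and Taylor's
formula gives
\[\big|w_x\cdot(1-U_x^TU_y)w_y-\theta\,e\cdot(w_x\times w_y)\big|
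\leq\frac{\theta^2}2\,|w_x||w_y|.\]
We insert this in \eqref{rot} and apply \eqref{pos} to the pair $(U\rho,Ub)$.
The result is
\[0\leq\M(\rho,b)-s\,\E_\rho\la\psi e,w\times\Dd w\ra
+\frac d2\,s^2\Lip(\psi)^2\,\E_\rho|w|_H^2.\]
Since this holds for every $s$, the discriminant is non-positive.
\end{proof}

\subsection{Proof of Theorem \ref{hydro}}

Estimate \eqref{main2} follows from \eqref{main}, \eqref{pos} and \eqref{init}.
To prove \eqref{main}, we may assume that $\rho_0$ has a smooth positive
density. Indeed, smoothing $\rho_0$ by the heat semigroup of $\Sigma$ does not
increase $\Ent(\rho_0|d\si)$. As the smoothing is removed, the laws at each time
converge weakly, and $\G$ is lower semicontinuous. Thus $\rho_t=f_t\mu$ with
$f_t$ smooth and positive. This also holds for $\alpha=0$, where the evolution
is a smooth flow. Below, $\E$ is the expectation under $\rho_t$.

Introduce the tangent vector fields
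\[\zeta=\e\grad\log f_t,\qquad
V=-\gamma\,\si\times\zeta-\alpha\zeta+\varphi\times\si.\]
By \eqref{ibp}, every deterministic $\phi$ satisfies
\begin{equation}\label{ward}
\E\la\phi,\si\times\Dd\si\ra=-\E\la\phi,\si\times\zeta\ra,\qquad
\E\dv_\mu\grad\la\phi,\si\ra=-\E\la\phi,\zeta\ra.
\end{equation}
The time derivative of $\Ent(\rho_t|\mu)$ is the expectation of the generator of
\eqref{controlled} applied to $\log f_t$. The precession does not contribute to
it, because it preserves $\mu$. Together with \eqref{ward}, this gives
\begin{equation}\label{deriv}
\frac d{dt}\,\e\Ent(\rho_t|\mu)=\E\la\zeta,V\ra,\qquad
\frac d{dt}\,\E\la\phi,\si\ra=\E\la\phi,V\ra.
\end{equation}

Next, put $b=u^\delta(t)$, $w=\si-b$ and
\[\omega=-\gamma\Dd b+\alpha\,b\times\Dd b+\varphi,\qquad
r=\partial_tb-\omega\times b.\]
Since $u$ is smooth and solves \eqref{skel}, we have $r\cdot b=0$ and
\begin{equation}\label{smooth}
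|r|_H+|\Dd r|_H\leq c\,\delta^2,\qquad
\Lip(\omega)+\Lip(b)+\max_x|(\Dd b)_x|\leq c.
\end{equation}
We also set
\[\eta=\zeta+P_\si\Dd b,\qquad Y=(w\times\Dd b)\times\si,\qquad
\J(\phi)=\E\la\phi,w\times\Dd w\ra.\]
Both $\eta$ and $Y$ are tangent at $\si$, and $|Y|_H\leq c\,|w|_H$. A direct
computation gives
\begin{equation}\label{V}
V-\omega\times\si=-\gamma\,\si\times\eta-\alpha\eta+\alpha Y.
\end{equation}
The first identity in \eqref{ward} can be rewritten as
\begin{equation}\label{ward2}
\E\la\phi,\si\times\Dd w\ra=-\E\la\phi\times\si,\eta\ra.
\end{equation}

We now differentiate the two parts of $\G$. By \eqref{M} and \eqref{deriv},
\[\frac d{dt}\M(\rho_t,b)=\E\la\eta,V\ra+\E\la\partial_tb,\Dd w\ra.\]
Here $\partial_tb=\omega\times\si-\omega\times w+r$. Hence \eqref{ward2} and
\eqref{V} yield
\begin{equation}\label{dM}
\begin{aligned}
\frac d{dt}\M(\rho_t,b)
&=\E\la\eta,V-\omega\times\si\ra-\J(\omega)+\E\la\Dd r,w\ra\\
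&=-\alpha\,\E|\eta|_H^2+\alpha\,\E\la\eta,Y\ra-\J(\omega)+\E\la\Dd r,w\ra.
\end{aligned}
\end{equation}
For the second part, we use $\frac12|w|_H^2=1-\la\si,b\ra$ and get
\[\frac d{dt}\,\frac12\E|w|_H^2=-\E\la b,V-\omega\times\si\ra-\E\la r,w\ra.\]
By \eqref{ward2} with $\phi=b$,
\[\E\la b,\si\times\eta\ra=-\E\la b,\si\times\Dd w\ra=-\J(b).\]
Moreover $\la b,\eta-Y\ra=-\la w,\eta-Y\ra$, by tangency. So \eqref{V} gives
\begin{equation}\label{dN}
\frac d{dt}\,\frac12\E|w|_H^2
=-\gamma\J(b)-\alpha\,\E\la w,\eta-Y\ra-\E\la r,w\ra.
\end{equation}

We add \eqref{dM} and \eqref{dN}. By Young's inequality, the terms containing
$\alpha$ sum to at most $c\,\alpha\,\E|w|_H^2$. By Lemma \ref{current} and
\eqref{smooth}, $|\J(\omega)|+|\J(b)|\leq c\,\G(\rho_t,b)$. The terms containing
$r$ are at most $c\,\delta^4+\E|w|_H^2$. Since $\E|w|_H^2\leq2\G(\rho_t,b)$, we
arrive at
\[\frac d{dt}\G(\rho_t,b)\leq c\,\big(\G(\rho_t,b)+\delta^4\big),\]
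and Gronwall's lemma gives \eqref{main}. \qed

\section{The large deviation result}\label{sec-ldp}

Let $\PP_\e$ be the law of the solution of \eqref{eq} on $[0,T]$, started from
$\pi_\e$. No regularity of the solutions of \eqref{llg} is assumed in this
section.

\begin{Theorem}\label{ldp}
Assume Hypotheses \ref{H1} and \ref{H2}, and let $T>0$.
\begin{enumerate}
\item For every $\alpha\geq0$ and every closed set $F\subset C([0,T];H)$,
\[\limsup_{\e\to0}\e\log\PP_\e(F)\leq-\inf_F\hat I_T.\]
\item Let $\alpha>0$ and let $O\subset C([0,T];H)$ be open. For every smooth
$u\in O\cap\W$,
\[\liminf_{\e\to0}\e\log\PP_\e(O)\geq-I_T(u)=-\hat I_T(u).\]
\item If in addition $d=2$ and $\inf_O\hat I_T<4\pi-\En(u_0)$, then
\[\liminf_{\e\to0}\e\log\PP_\e(O)\geq-\inf_O\hat I_T.\]
\end{enumerate}
Moreover, the laws $\PP_\e$ are tight in $C([0,T];H^{-1})$ as $\e\to0$. Every
limit point is carried by weak solutions of \eqref{llg} that satisfy
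$\sup_t\En(u(t))\leq\En(u_0)$.
\end{Theorem}

In part 3 we have $\En(u_0)<4\pi$. So $u_0$ has degree zero and $\kappa=1$, and
initial laws as in Hypothesis \ref{H2} exist whenever Hypothesis \ref{H1} holds.

We use the weak convergence approach in its relative entropy form \cite{DE}. A
controlled process is described by its law $\Q$, and the cost of the control is
$\e\Ent(\Q|\PP_\e)$. Let $B=\{v\in H:|v|\leq1\}$, with the metric of $H^{-1}$.
This is a compact space, whose topology is the weak topology of $H$. Put
$\X=C([0,T];B)$. The theorem will follow from three conditions.

\begin{quotation}
\noindent\emph{Condition 1.} For every $L>0$ there is a compact set $K\subset\X$
such that $\PP_\e(K^c)\leq e^{-L/\e}$ for small $\e$.

\medskip\noindent\emph{Condition 2.} Suppose that, along a sequence $\e\to0$,
the laws $\Q_\e$ converge on $\X$ to the Dirac mass at $u$ and
$\e\Ent(\Q_\e|\PP_\e)\to\ell<\infty$. Then $\hat I_T(u)\leq\ell$.

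\medskip\noindent\emph{Condition 3.} If $\alpha>0$ and $u\in\W$ is smooth, there
are laws $\Q_\e$ converging on $\X$ to the Dirac mass at $u$, such that
$\limsup\e\Ent(\Q_\e|\PP_\e)\leq I_T(u)$.
\end{quotation}

To see that they suffice, note first that for $u\in\W$ and $v\in\X$,
\[|v(t)-u(t)|_H^2\leq2\la u(t)-v(t),u(t)\ra.\]
As $u([0,T])$ is compact in $H$, convergence to $u$ in $\X$ is the same as
convergence to $u$ in $C([0,T];H)$.

Let $B_r(u)$ be a ball in $\X$. The law $\PP_\e(\cdot\,|B_r(u))$ has cost
$-\e\log\PP_\e(B_r(u))$. Applying Condition 2 along a diagonal sequence, we find
\begin{equation}\label{local}
\lim_{r\to0}\limsup_{\e\to0}\e\log\PP_\e(B_r(u))\leq-\hat I_T(u),
\qquad u\in\X.
\end{equation}
With Condition 1 and a finite covering, this gives the upper bound for closed
subsets of $\X$. If $F$ is closed in $C([0,T];H)$, the closure of $F\cap\X$ in
$\X$ adds only points outside $\W$, where $\hat I_T=+\infty$. This proves part
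1. Tightness follows from Condition 1, and \eqref{local} shows that $\hat I_T$
vanishes on the support of any limit point. In Condition 3 we have
$\Q_\e(O)\to1$, so part 2 follows from \eqref{ent2}. Part 3 follows from part 2
and Theorem \ref{two}.

\subsection{Proof of Theorem \ref{ldp}}

It remains to verify the three conditions. Let $\PP^\mu$ be the law of the
solution of \eqref{eq} started from $\mu$. By Hypothesis \ref{H2},
\begin{equation}\label{dom}
\PP_\e\leq\exp\big((\En(u_0)+o(1))/\e\big)\,\PP^\mu.
\end{equation}
We begin with a Feynman--Kac estimate.

\begin{Lemma}\label{FK}
Let $\alpha>0$ and let $Y(t,\si)$ be a smooth vector field on $\Sigma$. Then,
for $0\leq s<t\leq T$,
\[\E^{\PP^\mu}\exp\Big(\frac1\e\int_s^t
\big[\dv_\mu Y-\alpha^{-1}|Y|_H^2\big](r,\si(r))\,dr\Big)\leq1.\]
\end{Lemma}

\begin{proof}
Put $G=\e^{-1}(\dv_\mu Y-\alpha^{-1}|Y|_H^2)$. By \eqref{ibp} and Young's
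inequality, every smooth $g$ satisfies
\[\E_\mu[Gg^2]\leq\alpha\e\,\E_\mu|\grad g|_H^2=-\E_\mu[gLg].\]
Hence the solution of $\partial_rg+Lg+Gg=0$, $g(t)=1$, has a non-decreasing norm
in $L^2(\mu)$. The expectation in the statement equals $\E_\mu g(s)$, which is
therefore at most one.
\end{proof}

\medskip\noindent\emph{Proof of Condition 1.} Fix a smooth
$\phi:\T^d\to\R^3$ and let $\bar\phi$ be the lattice function given by its cell
averages. Let $F=\la\phi,\si\ra=\la\bar\phi,\si\ra$. The increment
$F(\si(t))-F(\si(s))$ is the sum of a martingale increment, with quadratic
variation at most $c\,\e(t-s)$, and of the two terms
\[\gamma\int_s^t\la\bar\phi,\si\times\Dd\si\ra\,dr,\qquad
\alpha\int_s^t\dv_\mu\grad F\,dr.\]
Each of these three variables $X$ satisfies
\begin{equation}\label{subg}
\E^{\PP^\mu}e^{\lambda X/\e}\leq e^{c\lambda^2(t-s)/\e},\qquad\lambda\in\R,
\end{equation}
with $c$ depending on $\phi$. For the martingale this is standard. For the last
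term it is Lemma \ref{FK} with $Y=\lambda\alpha\grad F$. For the remaining term,
Lemma \ref{current} with $b=0$ gives
\begin{equation}\label{cur0}
\big|\E_\rho\la\bar\phi,\si\times\Dd\si\ra\big|
\leq c\,\Lip(\bar\phi)\,\big(\e\Ent(\rho|\mu)\big)^{1/2}.
\end{equation}
By the equality case of \eqref{ent1}, it follows that
\[\e\log\E_\mu\exp\big(\lambda\la\bar\phi,\si\times\Dd\si\ra/\e\big)
\leq c\lambda^2.\]
Jensen's inequality in time and stationarity then give \eqref{subg}.

By H\"older's inequality, \eqref{subg} also holds for the increment of $F$.
Summing the resulting Gaussian tail bounds over dyadic intervals, we find that
the $C^{1/4}$ seminorm of $t\mapsto F(\si(t))$ exceeds $R\geq1$ with
$\PP^\mu$-probability at most $c\,e^{-R^2/(c\e)}$. We apply this to a sequence
$\phi_j$ dense in $H$, choosing $R_j$ so large that the $j$-th probability is at
most $e^{-(L+\En(u_0)+1+j)/\e}$. The paths in $\X$ that satisfy all these
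H\"older bounds form a compact set, by the Arzel\`a--Ascoli theorem. We conclude
by \eqref{dom}.

\medskip\noindent\emph{Proof of Condition 2.} Write $\E$ for the expectation
under $\Q_\e$, and $\rho_t$ for the marginals of $\Q_\e$. Put
$\bar\ell=\ell+\En(u_0)$. By \eqref{dom}, and since $\mu$ is invariant,
\begin{equation}\label{entb}
\sup_{t\leq T}\e\Ent(\rho_t|\mu)\leq\e\Ent(\Q_\e|\PP^\mu)\leq\bar\ell+o(1).
\end{equation}
Since $\Q_\e\ll\PP_\e$, Hypothesis \ref{H2} also gives $u(0)=u_0$.

\emph{Step 1: the energy and the constraint.} For smooth $b$, \eqref{pos} and
\eqref{entb} give
\begin{equation}\label{Mlim}
0\leq\limsup_{\e\to0}\M(\rho_t,b)\leq\bar\ell+\la\Delta b,u(t)\ra+\En(b).
\end{equation}
Optimizing over $b$, we obtain $\En(u(t))\leq\ell+\En(u_0)$ for every $t$.

Let $\Pi_\lambda$ be the projection on the lattice Fourier modes with
$a_p\geq2\lambda$. By Lemma \ref{high} and Hypothesis \ref{H1},
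\[\limsup_{\e\to0}\E|\Pi_\lambda\si(t)|_H^2\leq2\bar\ell/\lambda.\]
The remaining modes satisfy $|p|^2\leq\lambda/8$, and their coefficients
converge to those of $u(t)$. As $|\si(t)|_H=1$, it follows that
$1\leq|u(t)|_H^2+2\bar\ell/\lambda$ for all $\lambda$. Hence $|u(t)|=1$ almost
everywhere, and
\begin{equation}\label{strong}
\E|\si(t)-u(t)|_H^2\to0.
\end{equation}
The path $u$ is weakly continuous and has constant norm, so $u\in\W$.

\emph{Step 2: the current.} Fix $t$ and a smooth $\phi$. For $v\in H^1$ put
\[J(v)=-\sum_i\int\partial_i\phi\cdot(v\times\partial_iv).\]
For smooth $b$ and $w=\si(t)-b$, we have
\[\begin{aligned}
\la\phi,\si\times\Dd\si\ra=\la\phi,w\times\Dd w\ra&+\la\phi,w\times\Dd b\ra\\
&+\la\Dd(\phi\times b),w\ra+\la\phi,b\times\Dd b\ra.
\end{aligned}\]
The last three terms are affine in $w$. By the same expansion in the continuum,
the expectation of their sum converges to $J(u(t))-J(u(t)-b)$. By Lemma
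\ref{current}, \eqref{Mlim} and \eqref{strong}, the expectation of the first
term is asymptotically at most $c\,|u(t)-b|_H$ in absolute value, as long as $b$
stays bounded in $H^1$. Letting $b\to u(t)$ in $H^1$, we get
\[\E\la\phi,\si(t)\times\Dd\si(t)\ra\to J(u(t))=\la\phi,m(u(t))\ra.\]
By \eqref{cur0} and \eqref{entb}, the left-hand side is bounded uniformly in
$t$. Thus, for every $\phi\in C_c^\infty((0,T)\times\T^d;\R^3)$,
\begin{equation}\label{curlim}
\E\int_0^T\la\phi,\si\times\Dd\si\ra\,dt\to\int_0^T\la\phi,m(u)\ra\,dt.
\end{equation}

\emph{Step 3: the damping.} Let $\alpha>0$. For test functions $\phi,\psi$ as in
\eqref{curlim}, put $F=\la\phi,\si\ra$ and
$Y=(\si\times\phi-\psi)\times\si$. By \eqref{ibp},
\[\dv_\mu Y=\dv_\mu\grad F-\la\psi,\si\times\Dd\si\ra.\]
We apply Lemma \ref{FK} to $sY$, use \eqref{ent1} and \eqref{entb}, and optimize
over $s\in\R$. In view of \eqref{strong} and \eqref{curlim}, this gives
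\[\limsup_{\e\to0}\Big|\E\int_0^T\dv_\mu\grad F\,dt
-\int_0^T\la\psi,m(u)\ra\,dt\Big|
\leq2\sqrt{\bar\ell/\alpha}\;|u\times\phi-\psi|_{L^2(0,T;H)}.\]
The choice $\phi=0$ shows that $m(u)\in L^2(0,T;H)$. For general $\phi$, we let
$\psi\to u\times\phi$ in $L^2(0,T;H)$ and obtain
\begin{equation}\label{damp}
\E\int_0^T\dv_\mu\grad F\,dt\to\int_0^T\la\phi,m(u)\times u\ra\,dt.
\end{equation}

\emph{Step 4: the action.} The function $F$ vanishes at $t=0$ and $t=T$. Hence,
under $\PP_\e$, the variable $M=-\int_0^T(\partial_t+L)F\,dt$ is the final value
of a martingale with quadratic variation at most
$2\alpha\e\int_0^T|\phi^\delta|_H^2\,dt$. The exponential martingale and
\eqref{ent1} give
\[\E M\leq\e\Ent(\Q_\e|\PP_\e)+\alpha\int_0^T|\phi^\delta|_H^2\,dt.\]
By \eqref{curlim} and \eqref{damp}, in the limit the distribution
$g=\partial_tu-\gamma\,m(u)-\alpha\,m(u)\times u$ satisfies
\[\int_0^T\la\phi,g\ra\,dt-\alpha\int_0^T|\phi|_H^2\,dt\leq\ell\]
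for all $\phi$. If $\alpha=0$, the last term in $g$ is absent and this forces
$g=0$. If $\alpha>0$, it gives $\frac1{4\alpha}\int_0^T|g|_H^2\,dt\leq\ell$. In
both cases $I_T(u)\leq\ell$. Together with Step 1, this proves
$\hat I_T(u)\leq\ell$.

\medskip\noindent\emph{Proof of Condition 3.} Define $g$ as in Step 4. It is
smooth and orthogonal to $u$. Hence $u$ solves \eqref{skel} with
$\varphi=u\times g$, and $|\varphi|=|g|$. Let $\Q_\e$ be the law of the solution
of \eqref{controlled} started from $\pi_\e$. It is obtained from \eqref{eq} by
replacing $dW$ with $dW-(2\alpha\e)^{-1/2}\varphi\,dt$. By Girsanov's theorem,
\[\e\Ent(\Q_\e|\PP_\e)\leq\frac1{4\alpha}\int_0^T|\varphi^\delta|_H^2\,dt
\to I_T(u).\]
By Condition 1 and \eqref{ent2}, the laws $\Q_\e$ are tight in $\X$. By
\eqref{prepared} and Theorem \ref{hydro}, $\si(t)\to u(t)$ in $\Q_\e$-probability
for each $t$. So the Dirac mass at $u$ is the only limit point. \qed

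\appendix
\section{Appendix}

We collect the static estimates used above. The first is an exponential form of
the infrared bound of \cite{FSS}.

\begin{Lemma}\label{high}
Let $\lambda>0$ and let $\Pi_\lambda$ be the projection on the modes with
$a_p\geq2\lambda$. For every law $\rho$ on $\Sigma$,
\[\E_\rho|\Pi_\lambda\si|_H^2\leq\frac2\lambda\,\e\Ent(\rho|\mu)
+c\,\e\Lambda(\delta),\]
where $c$ depends only on $d$.
\end{Lemma}

\begin{proof}
If $h$ has mean zero, then \eqref{GD} with $b=(-\Dd)^{-1}h$ reads
\[\E_\mu e^{\la h,\si\ra/\e}\leq e^{\la h,(-\Dd)^{-1}h\ra/(2\e)}.\]
Averaging over a centered Gaussian $h$ with covariance $\e\lambda\Pi_\lambda$,
we obtain
\[\E_\mu\exp\Big(\frac\lambda{2\e}|\Pi_\lambda\si|_H^2\Big)
\leq\prod_{a_p\geq2\lambda}\Big(1-\frac\lambda{a_p}\Big)^{-3/2}
\leq\exp\Big(3\lambda\sum_{p\neq0}\frac1{a_p}\Big).\]
The lemma follows from \eqref{ent1} and \eqref{green}.
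\end{proof}

\begin{Lemma}\label{gibbs}
Estimate \eqref{init} holds.
\end{Lemma}

\begin{proof}
Consider first a constant profile $e\in S^2$. If $\bar\si$ is the spatial mean
of $\si$, then
\[\G(\nu_e,e)=-\e\log\E_\mu\exp\big(-(1-\bar\si\cdot e)/\e\big).\]
Under $\mu$ we can write $\bar\si=|\bar\si|\,n$, with $n$ uniform on $S^2$ and
independent of $|\bar\si|$. We have
\[1-\bar\si\cdot e\leq(1-|\bar\si|^2)+(1-n\cdot e).\]
Here $1-|\bar\si|^2=|\Pi_8\si|_H^2$, and $n\cdot e$ is uniform on $[-1,1]$.
Jensen's inequality and Lemma \ref{high} with $\rho=\mu$ give
\begin{equation}\label{const}
\G(\nu_e,e)\leq c\,\e\Lambda(\delta)+\e\log(4/\e).
\end{equation}

Now choose rotations $U_x$ with $U_xe=u_0(x)$, and let $w=\si-e$. The measure
$\nu_e$ is invariant under the translations and reflections of the lattice. So
$(w_x,w_y)$ and $(w_y,w_x)$ have the same law, and $\E|w_x|^2=\E|w|_H^2$. In
\eqref{rot} we may therefore replace $1-U_x^TU_y$ by its symmetric part
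$\frac12(U_x-U_y)^T(U_x-U_y)$. Since $\nu_{u_0}$ minimizes $\G(\cdot,u_0)$, we
obtain
\begin{equation}\label{lift}
\G(\nu_{u_0},u_0)\leq\G(U\nu_e,Ue)\leq\big(1+D(U)\big)\,\G(\nu_e,e),
\end{equation}
where $D(U)=\delta^{d-2}\sum_{\{x,y\}}\|U_x-U_y\|^2$.

If $u_0$ is homotopic to a constant, it has a smooth lift through the fibration
$SO(3)\to S^2$, $U\mapsto Ue$. Then $D(U)\leq c$. In general, for $v\neq-e$ let
$U(v)$ be the rotation of smallest angle that sends $e$ to $v$. Its derivative
in $v$ is bounded by $c/|v+e|$. With $U_x=U(u_0(x))$, neighbouring sites
therefore satisfy
\[\|U_x-U_y\|\leq c\,\min\{1,\ \delta/|u_0(x)+e|\}.\]
The average over $e\in S^2$ of the square of the right-hand side is at most
$c\,\delta^2\log\delta^{-1}$. Hence $D(U)\leq c\log\delta^{-1}$ for some $e$.

In both cases $1+D(U)\leq c\,\kappa$. Finally, $\kappa\,\e\log(4/\e)$ is at most
$c\,\kappa\,\e\Lambda(\delta)$ if $\e\geq\delta^6$, and at most $c\,\delta^4$
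otherwise. So \eqref{const} and \eqref{lift} give \eqref{init}.
\end{proof}

The last lemma shows that the scaling is optimal already for constant profiles.
Its proof is Mermin's argument \cite{Me}.

\begin{Lemma}\label{mermin}
For $e\in S^2$,
\[\E_{\nu_e}|\si-e|_H^2\geq c^{-1}\min\{1,\e\Lambda(\delta)\}.\]
Moreover, suppose that $\delta(\e)\to0$ and that there are laws $\pi_\e$ with
$\sup_\e\e\Ent(\pi_\e|\mu)<\infty$ and $\E_{\pi_\e}|\si-e|_H^2\to0$. Then
$\e\Lambda(\delta)\to0$.
\end{Lemma}

\begin{proof}
Take $e=e_3$ and $\lambda\geq1$. Let $\E$ refer to the measure proportional to
$e^{-\Phi/\e}d\si$, where $\Phi=\En_\delta(\si)-\lambda\la e_3,\si\ra$. For
$\lambda=1$ this is $\nu_e$. Put $q=\E[\si_x\cdot e_3]$, which does not depend
on $x$.

Let $\psi$ be a real normalized eigenfunction of $-\Dd$ with eigenvalue $a_p$.
Let $D$ be the derivative along the field $\psi e_1\times\si$, and let
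$G=\la\psi e_2,\si\ra$. Then $\E[DG]=-q$ and $D^2\Phi\leq a_p+\lambda$.
Integration by parts gives
\[\e\,\E[DG]=\E[G\,D\Phi],\qquad\E[(D\Phi)^2]=\e\,\E[D^2\Phi].\]
By the Cauchy--Schwarz inequality, $\E G^2\geq\e q^2/(a_p+\lambda)$. Summing
over an orthonormal basis of eigenfunctions, we get $1-q^2\geq s\,q^2$, where
$s=\e\sum_p(a_p+\lambda)^{-1}$. Therefore
\[\E|\si-e|_H^2=2(1-q)\geq1-q^2\geq\frac s{1+s}.\]
For $\lambda=1$, this and \eqref{green} prove the first statement.

By \eqref{ent1}, the measure just considered minimizes
$\e\Ent(\rho|\mu)+\frac\lambda2\E_\rho|\si-e|_H^2$. Hence
\[\frac s{1+s}\leq\frac2\lambda\,\e\Ent(\pi_\e|\mu)+\E_{\pi_\e}|\si-e|_H^2.\]
We use \eqref{green} and let first $\e\to0$ and then $\lambda\to\infty$. This
gives $\e\Lambda(\delta)\to0$.
\end{proof}

\end{document}
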